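\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Kn}{K_3^{(3)}(n)}

\title{Sharp ordered Ramsey bounds for weakly degenerate 3-graphs\\ versus complete tripartite 3-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, He, Lin and Liu proved that every weakly $d$-degenerate ordered $3$-graph $H$ on $t$ vertices satisfies $r_<(H,\Kn)\le t\,2^{C_dn^{2-c/d}}$. We prove that
\[
r_<\bigl(H,\Kn\bigr)\le t\binom{n+d}{d}^{Cn}\le t\,(n+1)^{Cdn}
\]
for an absolute constant $C$. For $d\ge2$ and large $n$ this is best possible, simultaneously in $t$, $d$ and $n$, up to the value of $C$. The proof also settles the tripartite Erd\H{o}s--Hajnal conjecture of Conlon, Fox and Sudakov, and gives the optimal dependence on the density in Nikiforov's blow-up theorem for triangles.
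\end{abstract}

\section{Introduction}

An \emph{ordered $3$-graph} is a $3$-uniform hypergraph with a linear order on its vertices. The ordered Ramsey number $r_<(H,F)$ is the least $N$ such that every red--blue colouring of the triples of $[N]$ contains an order-preserving blue copy of $H$ or an order-preserving red copy of $F$. We write $r(H,F)$ for the unordered Ramsey number. Let $\Kn$ be the complete tripartite $3$-graph whose parts are three consecutive intervals of size $n$.

A $3$-graph is \emph{weakly $d$-degenerate} if its vertices can be listed so that each vertex $v$ lies in at most $d$ edges that contain a vertex listed before $v$. This list need not agree with the given vertex order. Maximum degree at most $d$ implies weak $d$-degeneracy.

\paragraph{Previous results.}
Building on work of Conlon, Fox and Sudakov \cite{CFS12}, Balko and Vizer \cite{BV} proved that $r_<(H,\Kn)\le t\,2^{C_dn^{2-1/(1+cd^2)}}$ when $H$ has $t$ vertices and maximum degree $d$. Chen, He, Lin and Liu \cite{CHLL} proved that
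\begin{equation}\label{eq:old}
r_<(H,\Kn)\le t\,2^{C_dn^{2-c/d}}
\end{equation}
for every weakly $d$-degenerate $H$. To our knowledge this is the best general bound so far.

More is known for special unordered $3$-graphs. Let $J_s$ consist of all triples through one fixed vertex of an $(s+1)$-set. Fox and He \cite[Theorem 1.5]{FH} proved that
\begin{equation}\label{eq:FH}
r(J_s,\Kn)=\binom{n+s}{s}^{\Theta(n)}\qquad(s\ge3,\ n\ge1),
\end{equation}
with absolute implied constants. Conlon et al.\ \cite[Theorem 1.3]{CFG} proved $r(H,\Kn)\le2^{O_H(n\log n)}$ when the edges of $H$ can be listed so that each covers a new pair. This excludes $K_4^{(3)}$.

\paragraph{New results.}
We replace the exponent $C_dn^{2-c/d}$ in \eqref{eq:old} by $O(dn\log n)$, and we find the correct exponent in the whole range $d\ge2$.

\begin{theorem}\label{thm:main}
There are absolute constants $C,c,n_0>0$ with the following properties.
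\begin{enumerate}
\item[(i)] For all integers $d,n\ge1$, every weakly $d$-degenerate ordered $3$-graph $H$ on $t$ vertices satisfies
\[
r_<(H,\Kn)\le t\binom{n+d}{d}^{Cn}\le t\,(n+1)^{Cdn}.
\]
\item[(ii)] For all $d\ge2$, $t\ge d+2$ and $n\ge n_0$, some such $H$ satisfies $r_<(H,\Kn)\ge t\binom{n+d}{d}^{cn}$.
\end{enumerate}
\end{theorem}

Part (i) is the main result. Part (ii) is a short deduction from \eqref{eq:FH}.

By (i), \emph{every} fixed $3$-graph $H$ satisfies $r_<(H,\Kn)\le2^{O_H(n\log n)}$. Since $J_3\subseteq K_4^{(3)}$, both $r(K_s^{(3)},\Kn)$ and $r_<(K_s^{(3)},\Kn)$ are $2^{\Theta_s(n\log n)}$ for each fixed $s\ge4$. Also, an $n$-vertex ordered $3$-graph $H$ of interval chromatic number at most three is contained in $\Kn$. If it is weakly $d$-degenerate, we get $r_<(H,H)\le2^{O(dn\log n)}$, improving the diagonal bound $2^{C_dn^{2-c/d}}$ of \cite{CHLL}.

The new ingredient is the following theorem on coloured triangles.

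\begin{theorem}\label{thm:tri}
There is an absolute constant $C_0$ with the following property. Let $n\ge1$ be an integer, $L\ge1$ and $\omega>0$. Let $G_0$ be a tripartite graph with parts $X_0,Y_0,Z_0$, each of size at least $M$, whose triangles are coloured red and blue. Suppose that there are at least $e^{-L}|X_0||Y_0||Z_0|$ red triangles, and at most $\omega$ times as many blue triangles as red ones. Assume one of the following:
\begin{enumerate}
\item[(a)] $\omega=\eps^9$ with $0<\eps\le1$, and $\ln M\ge C_0(L^2/\eps+\eps n^2)$;
\item[(b)] $\omega\ge1$ and $\ln M\ge C_0(L^2+n^2\ln(2\omega))$;
\item[(c)] $\ln M\ge C_0n^2L$.
\end{enumerate}
Then there are $n$-subsets of $X_0$, $Y_0$ and $Z_0$ all of whose $n^3$ transversal triples are red triangles.
\end{theorem}

Part (c) is the classical bound of Erd\H{o}s \cite{Erd}, included for convenience. The bounds in \cite{BV,CHLL} rest on \cite[Lemma 3.3]{CFS12}, which needs $\ln M$ to be at least of order $e^{2L}n^{3/2}$. When $L\le n$, part (a) with $\eps=L/n$ needs only order $nL$.

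We obtain two further consequences. Call three disjoint $n$-sets in a $3$-graph a \emph{homogeneous triple of order $n$} if their transversal triples are all edges or all non-edges.

\begin{corollary}\label{cor:EH}
There is an absolute $c>0$ such that, for every $3$-graph $F$ on $h$ vertices and all large $N$, every $N$-vertex $3$-graph with no induced copy of $F$ has a homogeneous triple of order at least $c\ln N/(h^2\ln\ln N)$. The order $\ln N/\ln\ln N$ is best possible for $F=K_4^{(3)}$.
\end{corollary}

Conlon, Fox and Sudakov \cite{CFS12} obtained order $(\ln N)^{1/2+\delta(F)}$ and conjectured $(\ln N)^{1-o(1)}$; see \cite[Conjecture 3.16]{survey}.

\begin{corollary}\label{cor:Nik}
There is an absolute $c>0$ such that every $N$-vertex graph with at least $\gamma N^3$ triangles, where $\gamma\ge e^{-c\sqrt{\ln N}}$, contains $K_{n,n,n}$ with $n=\lfloor c\ln N/\ln(1/\gamma)\rfloor$.
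\end{corollary}

Random graphs show that this is optimal up to $c$. Nikiforov \cite{Nik} proved that one can take $n=\Omega(\gamma^3\ln N)$, and the best previous bound we know of is $\gamma^{1/2+o(1)}\ln N$ \cite{blow}. Gir\~ao, Hunter and Wigderson \cite{GHW} obtained the optimal dependence for blow-ups of triangle-free graphs. They identified the triangle case as the main barrier to the conjecture above.

\paragraph{Method and credit.}
We give red triangles positive weight and blue triangles negative weight, and pass to a subgraph maximising a normalised total weight (Lemma~\ref{lem:ext}). This is the main new step. It makes the pair marginals of the weight pseudorandom in a one-sided sense, while keeping control of the blue triangles on every edge.

We turn the one-sided control into two-sided control by the positivity-of-moments idea of Kelley and Meka \cite{KM}, which was developed for graphs in \cite{KLM,AFKLM}. We then select one vertex class by dependent random choice, as in \cite{GHW}. The embedding of $H$ in Section~\ref{sec:emb} is a streamlined form of the one in \cite{CHLL}, which builds on \cite{CFS12,BV}.

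\paragraph{Notation.}
From now on all implied constants are absolute. Finite sets carry the uniform probability measure $\mu$, and $\E$ denotes the average. For functions on $Z$ put $\ip fg=\E_zf(z)g(z)$. For a function $U$ on $X\times Z$ put $U_x=U(x,\cdot)$.

\section{Spread functions}

Let $K\ge2$ be an even integer. Call $U:X\times Z\to[0,\infty)$ \emph{$K$-spread} if
\[
\E_{x,z}\,U(x,z)\one_A(x)\one_D(z)\le\bigl(\mu(A)\mu(D)\bigr)^{1-1/K}
\qquad\text{for all }A\subseteq X,\ D\subseteq Z.
\]

\begin{lemma}\label{lem:spread}
Let $U$ be $K$-spread, let $B\ge1$, and let $\phi:Z\to[0,B]$.
\begin{enumerate}
\item[(i)] If $m,s>0$ and $\E\phi\le m$, then $\Pp_x(\ip{U_x}\phi\ge sm)\le(B/m)s^{-K}$.
\item[(ii)] If $\E\phi\le1$ and $1\le j\le K/2$, then $\E_x\ip{U_x}\phi^j\le2B$.
\item[(iii)] If $\E U=1$, then $\E U_x\ge1-1/K$ for every $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A=\{x:\ip{U_x}\phi\ge sm\}$. Write $\phi=\int_0^B\one_{\{\phi>\xi\}}\,d\xi$. Spreadness and H\"older's inequality give
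\[
sm\,\mu(A)\le\int_0^B\bigl(\mu(A)\,\mu(\phi>\xi)\bigr)^{1-1/K}d\xi
\le\mu(A)^{1-1/K}B^{1/K}m^{1-1/K}.
\]
Rearranging proves (i).

(ii) By (i), the moment is at most $1+\int_1^\infty js^{j-1}Bs^{-K}ds=1+Bj/(K-j)\le2B$.

(iii) Take $A=X\setminus\{x\}$ and $D=Z$. Then
\[
1-\frac{\E U_x}{|X|}\le\Bigl(1-\frac1{|X|}\Bigr)^{1-1/K}\le1-\frac{1-1/K}{|X|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:KM}
Let $U:X\times Z\to[0,B]$ and $V:Y\times Z\to[0,B]$ be $K$-spread with $\E U=\E V=1$. Put $u_x=U_x/\E U_x$ and $v_y=V_y/\E V_y$. Then $u_x\le2U_x$ and $v_y\le2V_y$. Moreover:
\begin{enumerate}
\item[(i)] $\E_{x,y}\ip{u_x}{v_y}^j\le8B$ for $1\le j\le K/2$;
\item[(ii)] for every even $k$ with $2\le k\le K/2$ and every $\eps>0$,
\[
\Pp_{x,y}\bigl(|\ip{u_x}{v_y}-1|\ge\eps\bigr)\le8B\Bigl(\frac{2k}{\eps K}\Bigr)^k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:spread}(iii) gives $u_x\le(1-1/K)^{-1}U_x\le2U_x$, and likewise for $v_y$. Let $\phi:Z\to[0,2B]$ have mean $1$. Since $(1-1/K)^{-K/2}\le2$, Lemma~\ref{lem:spread}(ii) gives
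\begin{equation}\label{eq:mom}
\E_x\ip{u_x}\phi^j\le8B\qquad(1\le j\le K/2).
\end{equation}
Taking $\phi=v_y$ proves (i).

For $j\ge1$ define functions on $Z^j$ by
\[
F_j(z_1,\dots,z_j)=\E_x\prod_{i=1}^j(u_x(z_i)-1),\qquad
F'_j(z_1,\dots,z_j)=\E_y\prod_{i=1}^j(v_y(z_i)-1).
\]
Put $h(x,x')=\ip{u_x-1}{u_{x'}-1}=\ip{u_x}{u_{x'}}-1$. Expanding the power shows that $\E h^j=\E F_j^2\ge0$ for every $j\ge1$. So \eqref{eq:mom} with $\phi=u_{x'}$ and the binomial theorem give
\[
8B\ge\E(1+h)^{K/2}\ge\binom{K/2}{k}\E F_k^2\ge\Bigl(\frac K{2k}\Bigr)^k\E F_k^2.
\]
The same bound holds for $F_k'$. By the Cauchy--Schwarz inequality,
\[
\E_{x,y}\bigl(\ip{u_x}{v_y}-1\bigr)^k=\E\,F_kF'_k\le8B(2k/K)^k.
\]
As $k$ is even, Markov's inequality proves (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:tri}}

\subsection{An extremal subgraph}

Suppose that each triangle of $G_0$ has a real weight that is at most $1$ and may be negative. Let $G$ be a subgraph of $G_0$ with non-empty parts $X\subseteq X_0$, $Y\subseteq Y_0$, $Z\subseteq Z_0$. Let $w_G(x,y,z)$ be the weight of $xyz$ if it is a triangle of $G$, and $0$ otherwise. Let $w(G)$ be the sum and $\lambda(G)$ the average of $w_G$ over $X\times Y\times Z$. Write $G_{XZ}$ and $G_{YZ}$ for the edge sets of $G$ between the indicated parts.

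\begin{lemma}\label{lem:ext}
Let $K\ge2$ be even and $B\ge1$, and suppose that $\lambda(G_0)\ge B^{-1/2}$. Then $G_0$ has a subgraph $G$, with parts $X,Y,Z$ and $\lambda=\lambda(G)>0$, satisfying the following.
\begin{enumerate}
\item[(i)] Each of $|X|/|X_0|$, $|Y|/|Y_0|$, $|Z|/|Z_0|$ is at least $B^{-K}$.
\item[(ii)] The functions
\[
U(x,z)=\lambda^{-1}\E_yw_G,\qquad V(y,z)=\lambda^{-1}\E_xw_G,\qquad W(x,y)=\lambda^{-1}\E_zw_G
\]
have mean $1$ and take values in $[0,B]$. Both $U$ and $V$ are $K$-spread.
\item[(iii)] There are $\alpha,\beta\ge1/B$ such that $a=\alpha^{-1}\one_{G_{XZ}}$ and $b=\beta^{-1}\one_{G_{YZ}}$ are $K$-spread and, for every $\Delta>0$,
\[
\E\,U\one_{\{U>\Delta a\}}\le\Delta^{-1/4},\qquad \E\,V\one_{\{V>\Delta b\}}\le\Delta^{-1/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=1-1/K$. For the edge set $T$ of a bipartite graph, define
\[
\|T\|=\max_{A,D}\frac{|T\cap(A\times D)|}{(|A||D|)^q},
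\]
where $A$ and $D$ range over non-empty subsets of the two sides. This quantity is unaffected by isolated vertices, and it does not increase when edges are deleted. Among all subgraphs with $w(G)>0$, choose $G$ to maximise
\[
\Phi(G)=\frac{w(G)}{(|X||Y||Z|)^q\,\bigl(\|G_{XZ}\|\,\|G_{YZ}\|\bigr)^{1/4}}.
\]

Put $\alpha=\|G_{XZ}\|(|X||Z|)^{-1/K}$ and $\beta=\|G_{YZ}\|(|Y||Z|)^{-1/K}$. By the definition of $\|\cdot\|$, the functions $a$ and $b$ are $K$-spread, and $\alpha,\beta\le1$. Also $\alpha$ is at least the density of $G_{XZ}$, which is at least $\lambda$ because all weights are at most $1$. Similarly $\beta\ge\lambda$. We have
\[
\Phi(G)=\lambda\,(\alpha\beta)^{-1/4}\bigl(|X|^3|Y|^3|Z|^2\bigr)^{1/(4K)},
\qquad \lambda\le\lambda(\alpha\beta)^{-1/4}\le\lambda^{1/2},
\]
and the corresponding statements hold for $G_0$. Put $\nu=|X||Y||Z|/(|X_0||Y_0||Z_0|)$. Then $\Phi(G)\ge\Phi(G_0)$ implies
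\[
\lambda^{1/2}\nu^{1/(2K)}\ge\lambda(G_0)\ge B^{-1/2}.
\]
As $\lambda,\nu\le1$, we get $\nu\ge B^{-K}$ and $\lambda\ge1/B$. This proves (i), and shows that $\alpha,\beta\ge1/B$ and $U,V,W\le B$.

The functions $U,V,W$ have mean $1$ by definition. If one of them were negative at some pair, deleting that edge would increase $w(G)$ without increasing the denominator of $\Phi$. So all three are non-negative.

Let $A\subseteq X$ and $D\subseteq Z$, and let $G'$ be the subgraph of $G$ induced on the parts $A,Y,D$. Then $w(G')/w(G)=\E\,U\one_A\one_D$. If this ratio is positive, then $\Phi(G')\le\Phi(G)$ shows that it is at most $(\mu(A)\mu(D))^q$. Thus $U$ is $K$-spread, and so is $V$ by symmetry.

Finally, let $T=\{U>\Delta a\}$. Since $U$ vanishes off $G_{XZ}$, we have $T\subseteq G_{XZ}$ and $\one_T\le(\alpha/\Delta)U$. As $U$ is $K$-spread,
\[
|T\cap(A\times D)|\le\frac\alpha\Delta|X||Z|\bigl(\mu(A)\mu(D)\bigr)^q=\frac{\|G_{XZ}\|}{\Delta}(|A||D|)^q .
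\]
Hence $\|T\|\le\|G_{XZ}\|/\Delta$. Let $G''$ be obtained from $G$ by replacing $G_{XZ}$ with $T$. Then $w(G'')/w(G)=\E\,U\one_T$. If this ratio is positive, then $\Phi(G'')\le\Phi(G)$ shows that it is at most $\Delta^{-1/4}$. The argument for $V$ is the same.
\end{proof}

\subsection{Weighted dependent random choice}

We use the K\H{o}v\'ari--S\'os--Tur\'an bound \cite{KST} in the following form. A bipartite graph of density at least $\gamma$, whose sides $A,A'$ both have size at least $n(2/\gamma)^n$, contains $K_{n,n}$. Indeed, $\gamma|A|\ge2n$, so by convexity an average $n$-subset of $A$ has at least $(\gamma/2)^n|A'|\ge n$ common neighbours.

\begin{lemma}\label{lem:drc}
Let $B\ge2$, $0<\tau\le1$ and $R\subseteq X\times Y\times Z$. Suppose that $u:X\times Z\to[0,2B]$ and $v:Y\times Z\to[0,2B]$ satisfy
\[
\E_{x,y}\ip{u_x}{v_y}^n\le8B,\qquad
\Pp_{x,y}\bigl(\E_z\,u_x(z)v_y(z)\one_R(x,y,z)\ge\tau\bigr)\ge\frac1{4B}.
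\]
If $|X|,|Y|,|Z|\ge B^{24n}\tau^{-2n^2}$, then $R$ contains a product of three $n$-sets.
\end{lemma}

\begin{proof}
Put $Q=(2B)^n$ and $\gamma=\tau^n/(40B^2)$. We have $n^2Q^2\le B^{6n}$ and $2/\gamma\le B^9\tau^{-n}$. Hence $X,Y,Z$ all have size at least $n^2Q^2(2/\gamma)^{n+1}$.

Choose $z_1,\dots,z_n\in Z$ and $s,s'\in[0,Q]$ uniformly and independently. Put
\[
A=\Bigl\{x:\prod_iu_x(z_i)>s\Bigr\},\qquad A'=\Bigl\{y:\prod_iv_y(z_i)>s'\Bigr\}.
\]
Let $T$ be the set of $(x,y)\in A\times A'$ with $(x,y,z_i)\in R$ for all $i$. Let $I$ be the indicator of the event that two of the $z_i$ coincide. Measuring $T$ in $X\times Y$, we have
\begin{align*}
\E\,\mu(T)&=Q^{-2}\,\E_{x,y}\bigl(\E_z\,u_xv_y\one_R\bigr)^n\ge Q^{-2}\tau^n/(4B)=10B\gamma Q^{-2},\\
\E\,\mu(A)\mu(A')&=Q^{-2}\,\E_{x,y}\ip{u_x}{v_y}^n\le8BQ^{-2},\\
\E I&\le n^2/|Z|\le\gamma Q^{-2}.
\end{align*}
So some outcome satisfies $\mu(T)-\gamma\mu(A)\mu(A')-I\ge\gamma Q^{-2}$. In this outcome the $z_i$ are distinct, and $T$ has density at least $\gamma$ in $A\times A'$. Moreover $\mu(A),\mu(A')\ge\mu(T)\ge\gamma Q^{-2}$, so $|A|,|A'|\ge n(2/\gamma)^n$. Thus $T$ contains a $K_{n,n}$. Together with $\{z_1,\dots,z_n\}$, it gives the required product.
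\end{proof}

\subsection{Completing the proof}

For (c), let $R$ be the set of red triangles of $G_0$ and put $\tau=e^{-L}/2$. Then $\E_z\one_R\ge\tau$ for at least a $\tau$-fraction of the pairs $(x,y)$. Apply Lemma~\ref{lem:drc} with $u=v=1$ and $B=1/\tau$.

Part (a) with $\eps>1/100$ follows from (b) with $\omega=1$, after enlarging $C_0$. So assume $\eps\le1/100$ in case (a), and put $\eps=1/100$ in case (b). We treat the two cases together until the last step.

\paragraph{Step 1: parameters.}
Put $B=e^{10L}$ and $\Delta=\eps^{-4}$. Let $k$ be the least even integer with $2^k\ge B^3$, and let $K$ be the least even integer with $K\ge\max(2n,4k/\eps)$. Then $K=O(n+L/\eps)$ and $k,n\le K/2$. Since also $K\ge k+1/\eps$, we have
\begin{equation}\label{eq:par}
\Bigl(\frac{2k}{\eps K}\Bigr)^k\le B^{-3},\qquad 2^{-K}\le\eps B^{-3}.
\end{equation}

Give each red triangle weight $1$ and each blue triangle weight $-1/(2\omega)$. Then $\lambda(G_0)\ge e^{-L}/2\ge B^{-1/2}$. Take $G,X,Y,Z,U,V,W,a,b$ from Lemma~\ref{lem:ext}, and define $u,v$ as in Lemma~\ref{lem:KM}. Let $R$ and $R'$ be the sets of red and blue triangles of $G$, respectively.

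For an edge $xy$ of $G$, the product $a_x(z)b_y(z)$ equals $1/(\alpha\beta)$ if $xyz$ is a triangle of $G$, and is $0$ otherwise. Hence $W(x,y)\ge0$ gives
\begin{equation}\label{eq:edge}
\E_z\,a_xb_y\one_{R'}\le2\omega\,\E_z\,a_xb_y\one_R\qquad\text{for every edge $xy$ of $G$}.
\end{equation}

\paragraph{Step 2: many typical edges.}
Write $u_x=u_x^++u_x^-$, where $u_x^+=u_x\one_{\{U_x>\Delta a_x\}}$. Split $v_y$ in the same way, using $V$ and $b$. Then
\begin{equation}\label{eq:light}
u_x^-\le2\Delta a_x,\qquad v_y^-\le2\Delta b_y.
\end{equation}
Call $x$ \emph{good} if $\E u_x^+\le4\eps$, and call $y$ \emph{good} if $\E v_y^+\le4\eps$. Since $\E_yW(x,y)=\E U_x$, Lemma~\ref{lem:ext}(iii) gives
\[
\E\,W\one_{\{x\text{ not good}\}}=\E_x\bigl[\one_{\{x\text{ not good}\}}\E U_x\bigr]
\le\frac{\E\,U\one_{\{U>\Delta a\}}}{4\eps}\le\frac14 .
\]
The same holds for $y$. The function $W$ has mean $1$, is at most $B$, and is supported on edges of $G$. So the edges $xy$ of $G$ with both ends good have measure at least $1/(2B)$ in $X\times Y$.

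Let $P$ be the set of those edges that also satisfy the four conditions below. After each condition we bound the measure of the edges it removes, using \eqref{eq:par}.
\begin{enumerate}
\item[(P1)] $\ip{u_x}{v_y}\ge1-\eps$. By Lemma~\ref{lem:KM}(ii), this removes at most $8B^{-2}$.
\item[(P2)] $\ip{u_x^+}{V_y}\le8\eps$ and $\ip{U_x}{v_y^+}\le8\eps$. For a fixed good $x$, apply Lemma~\ref{lem:spread}(i) to $V$ with $\phi=u_x^+\le2B$, $m=4\eps$ and $s=2$. Argue symmetrically for a fixed good $y$. Each inequality removes at most $B^{-2}$.
\item[(P3)] $\E b_y\le2$. By Lemma~\ref{lem:spread}(i) for $b$, with $\phi=1$, $m=1$ and $s=2$, this removes at most $B^{-2}$.
\item[(P4)] $\ip{a_x}{b_y}\le4$. For a fixed $y$ satisfying (P3), apply Lemma~\ref{lem:spread}(i) to $a$ with $\phi=b_y\le B$ and $m=s=2$. This removes at most a further $B^{-2}$.
\end{enumerate}
Therefore $\mu(P)\ge1/(2B)-12B^{-2}\ge1/(4B)$. Recall that $u_x\le2U_x$ and $v_y\le2V_y$. For $(x,y)\in P$, conditions (P1) and (P2) give
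\begin{equation}\label{eq:lower}
\ip{u_x^-}{v_y^-}\ge\ip{u_x}{v_y}-\ip{u_x^+}{v_y}-\ip{u_x}{v_y^+}\ge1-33\eps.
\end{equation}

\paragraph{Step 3, case (a).}
Let $(x,y)\in P$. By \eqref{eq:light}, the function $u_x^-v_y^-$ is supported on those $z$ for which $xyz$ is a triangle of $G$. By \eqref{eq:light}, \eqref{eq:edge} and (P4),
\[
\E_z\,u_x^-v_y^-\one_{R'}\le4\Delta^2\cdot2\omega\cdot4=32\eps.
\]
With \eqref{eq:lower}, this gives $\E_z\,u_xv_y\one_R\ge\tau$, where $\tau=1-65\eps=e^{-O(\eps)}$. The moment hypothesis of Lemma~\ref{lem:drc} holds by Lemma~\ref{lem:KM}(i). By Lemma~\ref{lem:ext}(i), its size hypothesis holds as soon as $\ln M$ is at least
\begin{equation}\label{eq:size}
(K+24n)\ln B+2n^2\ln(1/\tau).
\end{equation}
This is $O(nL+L^2/\eps+\eps n^2)$, and $2nL\le L^2/\eps+\eps n^2$. So Lemma~\ref{lem:drc} proves (a).

\paragraph{Step 3, case (b).}
Here $\Delta$ is an absolute constant. For $(x,y)\in P$, \eqref{eq:light} and \eqref{eq:lower} give $\ip{a_x}{b_y}\ge1/(8\Delta^2)$. By \eqref{eq:edge},
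\[
\E_z\,a_xb_y\one_R\ge\frac{\ip{a_x}{b_y}}{1+2\omega}\ge\frac1{24\Delta^2\omega}.
\]
Put $b'_y=b_y/2$ if $y$ satisfies (P3), and $b_y'=0$ otherwise. Lemma~\ref{lem:spread}(ii) gives $\E_{x,y}\ip{a_x}{b'_y}^n\le2B$. Apply Lemma~\ref{lem:drc} to $a$ and $b'$ with $\tau=1/(48\Delta^2\omega)$. The quantity \eqref{eq:size} is now $O(L^2+n^2\ln(2\omega))$, which proves (b). \qed

\section{The upper bound}\label{sec:emb}

Call a $3$-graph $\mathcal G$ on $[N]$ \emph{$(M,\delta,\rho)$-dense} if the following holds. Whenever $X,Y,Z$ lie in three disjoint intervals and each has size at least $M$, and a tripartite graph on $X,Y,Z$ has at least $\delta|X||Y||Z|$ triangles, at least a $\rho$-fraction of these triangles are edges of $\mathcal G$.

The next lemma is essentially the embedding argument of \cite{CHLL}. We include a proof because we need all $\rho\in(0,1)$ and a separate host for each edge.

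\begin{lemma}\label{lem:emb}
Let $d,M\ge1$, $0<\rho<1$ and $\delta=\rho^{3d}/(4d^2)$. Let $H$ be a weakly $d$-degenerate ordered $3$-graph on $t$ vertices, and let $N\ge(d+1)t\lceil2\rho^{-d}M\rceil$. For each $e\in E(H)$, let $\mathcal G_e$ be an $(M,\delta,\rho)$-dense $3$-graph on $[N]$. Then there is a strictly increasing map $f:V(H)\to[N]$ with $f(e)\in\mathcal G_e$ for all $e\in E(H)$.
\end{lemma}

\begin{proof}
Fix a list witnessing weak degeneracy. Let $m(v)$ be the number of edges whose first listed vertex is $v$, so that $\sum_vm(v)=e(H)\le dt$. Choose disjoint intervals $I_v\subseteq[N]$, arranged in the vertex order of $H$, with
\[
|I_v|=(m(v)+1)\lceil2\rho^{-d}M\rceil .
\]
Put $\ell_v=\rho^d|I_v|/(2d)$. We choose the images $f(v)\in I_v$ one at a time, following the list.

At any stage, make the following definitions for distinct unembedded vertices $y,z$.
\begin{itemize}
\item Let $i(y)$ count the edges $e=\{x,x',y\}$ with $x,x'$ embedded. Let $S_y$ be the set of $p\in I_y$ such that $\{f(x),f(x'),p\}\in\mathcal G_e$ for all these edges.
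\item Let $j(y,z)$ count the edges $e=\{x,y,z\}$ with $x$ embedded. Let $P_{yz}$ be the bipartite graph of pairs $(p,p')\in I_y\times I_z$ such that $\{f(x),p,p'\}\in\mathcal G_e$ for all these edges.
\end{itemize}
Weak degeneracy gives $i(y)+\sum_zj(y,z)\le d$. We always choose $f(v)\in S_v$, which ensures that $f(e)\in\mathcal G_e$ once $e$ is fully embedded. We also maintain two conditions, both trivial at the start:
\begin{enumerate}
\item[(1)] $|S_y|\ge\rho^{i(y)}|I_y|$;
\item[(2)] $P_{yz}$ has density at least $\rho^{j(y,z)}$ between any $A\subseteq I_y$ and $A'\subseteq I_z$ with $|A|\ge\ell_y$ and $|A'|\ge\ell_z$.
\end{enumerate}

Let $v$ be the next vertex. Discard $p\in S_v$ if, for some unembedded $z\ne v$, it has fewer than $\rho^{j(v,z)}|S_z|$ neighbours in $S_z$ in the graph $P_{vz}$. A vertex $z$ with $j(v,z)=0$ causes no discards, because $P_{vz}$ is complete. There are at most $d$ other vertices $z$. Each causes fewer than $\ell_v$ discards, by (2) and $|S_z|\ge\ell_z$. So at least $\rho^d|I_v|/2\ge(m(v)+1)M$ candidates remain.

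Consider one of the $m(v)$ edges $e=\{v,y,z\}$ with $y,z$ unembedded. Call $p\in I_v$ \emph{$e$-bad} if setting $f(v)=p$ would violate (2) for $y,z$. This means that there are sets $A_p\subseteq I_y$ and $A'_p\subseteq I_z$, of sizes at least $\ell_y$ and $\ell_z$, such that fewer than $\rho^{j(y,z)+1}|A_p||A_p'|$ edges of $P_{yz}$ between them form an edge of $\mathcal G_e$ with $p$.

Suppose that the set $X$ of $e$-bad vertices has size at least $M$. Form a tripartite graph on $X,I_y,I_z$ by joining each $p\in X$ to $A_p\cup A_p'$ and adding $P_{yz}$. By (2), each $p\in X$ lies in at least
\[
\rho^{j(y,z)}|A_p||A'_p|\ge\rho^d\ell_y\ell_z=\delta|I_y||I_z|
\]
triangles. Less than a $\rho$-fraction of these are edges of $\mathcal G_e$. This contradicts the density of $\mathcal G_e$, so $|X|<M$.

Hence some remaining candidate $p$ is not $e$-bad for any $e$. Set $f(v)=p$. Then (2) is preserved, since $P_{yz}$ changes only if $\{v,y,z\}\in E(H)$. Each $S_z$ is replaced by the neighbourhood of $p$ in $S_z$ in the graph $P_{vz}$, and $i(z)$ increases by $j(v,z)$. As $p$ was not discarded, (1) is preserved.
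\end{proof}

Theorem~\ref{thm:main}(i) is the case of the following theorem in which every $\mathcal G_e$ is the blue $3$-graph.

\begin{theorem}\label{thm:col}
There is an absolute constant $C$ with the following property. Let $d,n\ge1$, let $H$ be a weakly $d$-degenerate ordered $3$-graph on $t$ vertices, and let $N\ge t\binom{n+d}d^{Cn}$. For each $e\in E(H)$, let $\mathcal G_e$ be a $3$-graph on $[N]$ whose complement has no ordered copy of $\Kn$. Then there is a strictly increasing $f:V(H)\to[N]$ with $f(e)\in\mathcal G_e$ for all $e$.
\end{theorem}

\begin{proof}
Put $\Lambda=\ln\binom{n+d}d\ge\ln(d+1)$. The inequalities $\binom{n+d}{d}\ge(1+n/d)^d$ and $(1+x)^2\ge4x$, and the symmetry between $n$ and $d$, give
\[
\Lambda\ge\tfrac12d\ln(4n/d),\qquad\Lambda\ge\tfrac12n\ln(4d/n).
\]
For a value $\omega>0$ chosen below, put
\[
\rho=\frac\omega{1+\omega},\qquad\delta=\frac{\rho^{3d}}{4d^2},\qquad
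L=\ln\frac{1+\omega}\delta=\ln\bigl(4d^2(1+\omega)\bigr)+3d\ln\Bigl(1+\frac1\omega\Bigr)\ge1.
\]

Suppose that $M$ satisfies one of (a)--(c) in Theorem~\ref{thm:tri}. We claim that each $\mathcal G_e$ is $(M,\delta,\rho)$-dense. If not, take a tripartite graph witnessing this. Colour its triangles blue if they lie in $\mathcal G_e$, and red otherwise. The red triangles have density at least $(1-\rho)\delta=e^{-L}$, and there are at most $\omega$ times as many blue ones. Theorem~\ref{thm:tri} gives three $n$-sets, lying in disjoint intervals, with all transversal triples red. They form an ordered $\Kn$ in the complement of $\mathcal G_e$, a contradiction.

We now choose $\omega$ so that $L=O(\Lambda)$ and we may take $\ln M=O(n\Lambda)$.
\begin{itemize}
\item If $d\le n$, put $\eps=\Lambda/(2n)$ and $\omega=\eps^9$. Since $d\ln2\le\Lambda\le2n$, we have $d/(4n)\le\eps\le1$. Hence $L\le\ln(8d^2)+30d\ln(4n/d)=O(\Lambda)$. Use (a), noting that $L^2/\eps+\eps n^2=O(n\Lambda)$.
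\item If $n<d\le n^2$, put $\omega=d/n$. Then $L\le\ln(8n^5)+3n=O(n)=O(\Lambda)$. Use (b), noting that $L^2+n^2\ln(2d/n)=O(n\Lambda)$.
\item If $d>n^2$, put $\omega=d$. Then $L\le\ln(8d^3)+3=O(\ln(4d/n))=O(\Lambda/n)$. Use (c), noting that $n^2L=O(n\Lambda)$.
\end{itemize}
In each case $(d+1)\lceil2\rho^{-d}M\rceil\le3e^LM=e^{O(n\Lambda)}$, and Lemma~\ref{lem:emb} finishes the proof.
\end{proof}

\section{Sharpness and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The $3$-graph $J=J_{d+1}$ has $d+2$ vertices. Listing its central vertex first shows that it is weakly $d$-degenerate. Put $m=\lfloor t/(d+2)\rfloor$. Let $H$ consist of $m$ copies of $J$ on consecutive disjoint intervals, followed by $t-m(d+2)$ isolated vertices. Then $H$ is weakly $d$-degenerate.

Put $r=r(J,\Kn)$ and take $m$ consecutive blocks of $r-1$ vertices. Colour each block with no blue $J$ and no red $\Kn$, and colour all other triples blue. A red $\Kn$ is connected, so it would lie in one block. Hence there is none. In a blue ordered copy of $H$, each of the $m$ copies of $J$ must straddle a boundary between blocks. Different copies straddle different boundaries, but there are only $m-1$ boundaries. So there is no blue ordered $H$ either.

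We have $4(d+2)\le(d+1)^3\le\binom{n+d}d^3$. By \eqref{eq:FH}, there is an absolute $c'>0$ with
\[
r_<(H,\Kn)>m(r-1)\ge\frac{t\,r}{4(d+2)}\ge t\binom{n+d}d^{c'n-3}.
\]
Take $c=c'/2$ and $n_0=6/c'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:EH}]
Let $\Gamma$ be a $3$-graph on $[N]$ with no homogeneous triple of order $n$. Let $H$ be the complete $3$-graph on $V(F)$, which is weakly $h^2$-degenerate. Let $\mathcal G_e$ be $\Gamma$ if $e\in E(F)$, and the complement of $\Gamma$ otherwise. If $N\ge h(n+1)^{Ch^2n}$, then Theorem~\ref{thm:col} gives an induced copy of $F$. This proves the first assertion.

For sharpness we use a construction from \cite{CFS10}, in the form described in \cite[Section 2]{FH}. For large $n$ there is an $n$-vertex graph $A$ of girth greater than $4$ with an edge between any two disjoint sets of size at least $n^{11/12}/16$ \cite[Lemma 4.1]{FH}. So between any two sets of size at least $n^{11/12}$ there is both an adjacent pair and a non-adjacent pair.

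Put $N=\lfloor n^{n/40}\rfloor$, and label the pairs of $[N]$ independently and uniformly with vertices of $A$. Make a triple $x<y<z$ an edge if the labels of $xy$ and $xz$ are adjacent in $A$. As $A$ is triangle-free, this $3$-graph has no $K_4^{(3)}$.

Scanning from left to right shows that a homogeneous triple of order $3n$ contains one of order $n$ with parts $X<Y<Z$. For each $x\in X$, the labels from $x$ to $Y$, or those from $x$ to $Z$, must then take fewer than $n^{11/12}$ values. For fixed $X,Y,Z$ these events are independent over $x$, and each has probability at most $2^{n+1}n^{-n/12}$. Since $N^{3n}(2^{n+1}n^{-n/12})^n\to0$, some labelling gives no homogeneous triple of order $3n=O(\ln N/\ln\ln N)$. Other values of $N$ follow by taking induced subgraphs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Nik}]
Let $X_0,Y_0,Z_0$ be three copies of the vertex set, joined as in the given graph, and colour every triangle red. Put $L=\ln(1/\gamma)$. Then $L\ge1$, because $\gamma\le1/6$. If $c\le1/2$, the assumption $L\le c\sqrt{\ln N}$ gives $n\ge L$. Apply Theorem~\ref{thm:tri}(a) with $\eps=L/n$. It requires $\ln N\ge2C_0nL$, which holds if $c\le1/(2C_0)$. The three resulting $n$-sets are disjoint in the original graph, since it has no loops.
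\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFKLM} A. Abboud, N. Fischer, Z. Kelley, S. Lovett and R. Meka, New graph decompositions and combinatorial Boolean matrix multiplication algorithms, Proc. STOC 2024.

\bibitem{BV} M. Balko and M. Vizer, On ordered Ramsey numbers of tripartite 3-uniform hypergraphs, SIAM J. Discrete Math. 36 (2022), 214--228.

\bibitem{CHLL} W. Chen, Z. He, Q. Lin and M. Liu, Ordered Ramsey numbers of 3-uniform hypergraphs with bounded weak degeneracy, arXiv:2609.16767 (2026).

\bibitem{CFG} D. Conlon, J. Fox, B. Gunby, X. He, D. Mubayi, A. Suk and J. Verstra\"ete, On off-diagonal hypergraph Ramsey numbers, Int. Math. Res. Not. 2025, no. 11, rnaf122.

\bibitem{CFS10} D. Conlon, J. Fox and B. Sudakov, Hypergraph Ramsey numbers, J. Amer. Math. Soc. 23 (2010), 247--266.

\bibitem{CFS12} D. Conlon, J. Fox and B. Sudakov, Erd\H{o}s--Hajnal-type theorems in hypergraphs, J. Combin. Theory Ser. B 102 (2012), 1142--1154.

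\bibitem{survey} D. Conlon, J. Fox and B. Sudakov, Recent developments in graph Ramsey theory, in \emph{Surveys in Combinatorics 2015}, Cambridge Univ. Press, 49--118.

\bibitem{Erd} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, Israel J. Math. 2 (1964), 183--190.

\bibitem{blow} \emph{Finding blowups one vertex at a time}, preprint, arXiv:2605.23301 (2026).

\bibitem{FH} J. Fox and X. He, Independent sets in hypergraphs with a forbidden link, Proc. Lond. Math. Soc. 123 (2021), 384--409. Numbering as in arXiv:1909.05988.

\bibitem{GHW} A. Gir\~ao, Z. Hunter and Y. Wigderson, Blowups of triangle-free graphs, Advances in Combinatorics 2025:10.

\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka, Explicit separations between randomized and deterministic Number-on-Forehead communication, Proc. STOC 2024.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, Proc. FOCS 2023.

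\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, Colloq. Math. 3 (1954), 50--57.

\bibitem{Nik} V. Nikiforov, Graphs with many $r$-cliques have large complete $r$-partite subgraphs, Bull. Lond. Math. Soc. 40 (2008), 23--25.

\end{thebibliography}
\end{document}
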